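# Maximum Entropy Spanning Trees in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of finding edge weights under which a random spanning tree has prescribed marginals. For a graph with $m$ edges and any positive point of its spanning tree polytope, we give a randomized algorithm that matches every marginal within a factor $e^{\pm\epsilon}$ in $\widetilde O(m\epsilon^{-4})$ operations. No assumption is made on the distance from the point to the boundary of the polytope. The analysis rests on a new inequality, which says that a weighted random spanning tree is nearly a minimum spanning tree for small powers of its own effective resistances. The inequality also shows that weights within a factor $m^{O(1/\epsilon)}$ of the target marginals always suffice, and we prove that the order of this exponent is optimal. When the target lies outside the polytope, the same algorithm approximates all ideal edge loads of the graph in relative error.

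## 1. Introduction

Rounding a fractional solution to a random spanning tree is a basic step in combinatorial optimization. The distribution of largest entropy with given edge marginals has been especially useful for this purpose, most notably for the traveling salesman problem (Oveis Gharan et al., 2011; Asadpour et al., 2017; Karlin et al., 2021). It gives each tree a probability proportional to a product of edge weights. Once the weights are known, a tree can be sampled in nearly linear time (Anari et al., 2021). The expensive step is to find the weights.

Asadpour et al. (2017) introduced the problem of matching the marginals up to a factor $1+\epsilon$ and solved it in polynomial time. Their combinatorial algorithm adjusts one edge at a time and evaluates determinants after each adjustment, and such schemes are still in use (arXiv:2612.16418). General results on maximum entropy distributions are due to Singh and Vishnoi (2014) and Straszak and Vishnoi (2019). The problem is also an instance of frame scaling. For a graph with $n$ vertices and $m$ edges, the frame scaling algorithm of Dadush and Ramachandran (2024) takes $O(m^3\log(m/\epsilon))$ iterations. That of Jambulapati et al. (2025) takes about $mn^{\omega-1}$ operations times the logarithm of the aspect ratio of the exact weights, where $\omega\geq 2$ is the matrix multiplication exponent. This logarithm can be of order $n$, and on the boundary of the polytope exact weights do not exist. To our knowledge, it has remained open whether the weights can be found in nearly linear time, even for constant $\epsilon$.

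This paper answers the question affirmatively. Our algorithm needs only a polylogarithmic number of rounds for constant $\epsilon$, and each round estimates the effective resistances once. We also determine how large the weights have to be. A factor $m^{O(1/\epsilon)}$ between the weights and the target marginals is always enough, and a factor $m^{\Omega(1/\epsilon)}$ is sometimes necessary.

Our approach is to relax the equation that defines the weights. We multiply the target marginal of each edge by a small power of its effective resistance. The solutions of the relaxed equation are $\ell_p$ Lewis weights with $p$ close to zero, so their existence follows from the contraction argument of Cohen and Peng (2015). The main task is to show that the relaxation changes every marginal only slightly. We do this by comparing the resistance moments of the random tree with those of an arbitrary tree.

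The relaxed equation is then solved by repeatedly lowering the weights of overloaded edges. This step borrows the monotone price adjustment of auction algorithms (Kelso and Crawford, 1982; Bertsekas, 1988). The general principle that a slack of $\epsilon$ limits the range of the prices is familiar from allocation and matroid packing (Agrawal et al., 2018; Quanrud, 2024).

Fast algorithms are known for two related tasks. Swap rounding (Chekuri et al., 2010) preserves marginals and has a nearly linear time implementation (Chekuri et al., 2021), but its output is in general not a maximum entropy distribution. The strength and the arboricity of a graph can be approximated in nearly linear time (see Quanrud, 2024). These two numbers describe the extreme values of the ideal loads of Thorup (2007). All ideal loads can be computed exactly in $mn^{1+o(1)}$ time (Cen et al., 2025), and our algorithm approximates all of them in nearly linear time.

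Our running time is polynomial in $1/\epsilon$, whereas the frame scaling algorithms above reach high accuracy. In particular, we do not claim a nearly linear time version of the algorithm of Karlin et al. (2021), whose analysis requires much more accurate marginals.

Section 2 formulates the problem and states the main result. The relaxation is analyzed in Section 3, first for targets in the polytope and then for general targets. The algorithm is given in Section 4, and the lower bound on the weights in Section 5. Proofs are collected in the appendices.

## 2. A General Framework of Marginal Fitting

Let $G=(V,E)$ be a connected loopless multigraph with $n$ vertices and $m\geq 2$ edges, and set $L=\log(2m)$. For $F\subset E$, we write $x(F)=\sum_{e\in F}x_e$, and $\operatorname{rk}(F)$ is the size of a largest forest in $F$. Products, powers and inequalities of vectors are taken entrywise, and $t_+=\max(t,0)$.

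### 2.1 Problem Description

Positive weights $\lambda\in\mathbb R^E$ define a distribution on the spanning trees of $G$ by
$$\mu_\lambda(T)\propto\prod_{e\in T}\lambda_e .$$
By Jensen's inequality, $\mu_\lambda$ has the largest entropy among all distributions with the same edge marginals. Let $R_e(\lambda)$ be the effective resistance between the endpoints of $e$ when the conductances are $\lambda$. Kirchhoff's formula gives the marginals as
$$z_e(\lambda)=\mathbb P_{T\sim\mu_\lambda}(e\in T)=\lambda_eR_e(\lambda).$$

The convex hull of the indicator vectors of spanning trees is (Edmonds, 1971)
$$P(G)=\{x\geq0:\ x(E)=n-1,\ x(F)\leq \operatorname{rk}(F)\text{ for all }F\subset E\}.$$
A set $F$ is *tight* for $x$ if $x(F)=\operatorname{rk}(F)$. Given a positive $x\in P(G)$, we want weights $\lambda$ such that $z(\lambda)$ is close to $x$ on every edge.

It is convenient to allow an arbitrary positive target $c\in\mathbb R^E$. By a theorem of Fujishige (1980), there is a unique $x=x(c)\in P(G)$ such that
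$$\{e: x_e/c_e\leq b\}\ \text{ is tight for every } b\geq 0. \tag{1}$$
This point is the lexicographically optimal base for $c$, and the ratios $\ell_e=x_e/c_e$ are the *ideal loads*. Taking $b=0$ shows that $x(c)$ is positive. It does not change when $c$ is multiplied by a scalar, and $x(c)=c$ when $c\in P(G)$.

Let $U=\max_ec_e/\min_ec_e$. We count real arithmetic operations, including exponentials and logarithms. The notation $\widetilde O$ hides a fixed power of $\log(mU/(\epsilon\delta))$.

**Theorem 1.** *Let $c\in\mathbb R^E$ be positive and let $\epsilon,\delta\in(0,1)$. There is a randomized algorithm that uses $\widetilde O(m\epsilon^{-4})$ operations in expectation and, with probability at least $1-\delta$, returns positive weights $\lambda$ such that*
$$e^{-\epsilon}x_e(c)\leq \mathbb P_{T\sim\mu_\lambda}(e\in T)\leq e^{\epsilon}x_e(c)\qquad\text{for all }e\in E .$$
*It estimates the effective resistances $O(\epsilon^{-2}\log m\,\log(mU/\epsilon))$ times. If $c\in P(G)$, then on the same event*
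$$\max_eR_e(\lambda)\leq(2m)^{150/\epsilon}\min_eR_e(\lambda).$$

### 2.2 Examples

Different choices of the target lead to different applications.

**Example 1 (Maximum entropy rounding).** Take $c=x\in P(G)$, after deleting the edges with $x_e=0$. Anari et al. (2021) sample from any $\mu_\lambda$ within total variation distance $\delta$ in $O(m\log m\log(m/\delta))$ time. Together with Theorem 1, this rounds $x$ in $\widetilde O(m\epsilon^{-4})$ operations to a tree from a maximum entropy distribution with marginals $e^{\pm\epsilon}x$. The rounding step of Asadpour et al. (2017) uses a constant $\epsilon$, so it runs in nearly linear time.

**Example 2 (Ideal loads).** Let $c$ be a vector of edge capacities. One more resistance estimate for the output $\lambda$ gives all the ratios $z_e(\lambda)/c_e$. We thus obtain every ideal load $\ell_e$ within a factor $e^{\pm2\epsilon}$, however small it is compared with the largest load.

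## 3. Relaxation by Effective Resistance

The equation $z(\lambda)=c$ may have no solution, even for $c\in P(G)$. For a small $\eta\in(0,1)$, we replace it by
$$z_e(\lambda)=c_eR_e(\lambda)^{\eta},\qquad e\in E. \tag{2}$$
Equivalently, $\lambda=c\,r^{\eta-1}$, where $r=R(\lambda)$ is a fixed point of the map
$$\Psi_c(r)=R(c\,r^{\eta-1}).$$

**Proposition 2.** *The map $\Psi_c$ has a unique positive fixed point $r^*$. For any positive $r$, the inequality $r\leq\Psi_c(r)$ implies $r\leq r^*$, and $r\geq\Psi_c(r)$ implies $r\geq r^*$.*

The error of the relaxation is the factor $R_e^\eta$ in (2). The following lemma is our tool for controlling it.

**Lemma 3.** *Let $\lambda$ be any positive weights, and write $R=R(\lambda)$ and $z=z(\lambda)$. For every $x\in P(G)$ and $0<a\leq 1/2$,*
$$\sum_e z_eR_e^{a}\leq e^{3a}\sum_e x_eR_e^{a}\qquad\text{and}\qquad \sum_e x_eR_e^{-a}\leq e^{3a}\sum_e z_eR_e^{-a}.$$

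To interpret the first inequality, give each edge the length $R_e^a$. Then the expected length of a tree drawn from $\mu_\lambda$ is at most $e^{3a}$ times that of a minimum spanning tree. The factor depends on neither the graph nor the weights, and it tends to one as $a\to0$.

### 3.1 The Case of Feasible Targets

Suppose that $c=x\in P(G)$ and that $\lambda$ solves (2). Then $z=xR^\eta$, so Lemma 3 compares two moments of $R$ under $x$ whose orders differ by $\eta$. Iterating the comparison bounds the moments of higher order, and hence the extreme values of $R$.

**Proposition 4.** *Suppose $\eta L\leq1/9$. Consider a connected loopless multigraph with at most $m$ edges, and a positive point $x$ of its spanning tree polytope. The fixed point $r^*$ of $\Psi_x$ satisfies*
$$|\log r_e^*|\leq5\sqrt{L/\eta}\qquad\text{for all }e.$$

The relaxation therefore changes each marginal by a factor of at most $\exp(5\sqrt{\eta L})$. The choice $\eta=\epsilon^2/(25L)$ gives weights with
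$$e^{-\epsilon}\leq \frac{z_e(\lambda)}{x_e}\leq e^{\epsilon}\qquad\text{and}\qquad (2m)^{-25/\epsilon}\leq\frac{\lambda_e}{x_e}\leq(2m)^{25/\epsilon}. \tag{3}$$
These bounds are uniform over all positive points of the polytope.

### 3.2 General Targets

We now allow a general target and an inexact solution of (2). Set $\kappa=\eta/(1-\eta)$, and define the *quota* and the *residual* of an edge by
$$u_e(\lambda)=c_e\left(\frac{c_e}{\lambda_e}\right)^{\kappa},\qquad s_e(\lambda)=\log\frac{z_e(\lambda)}{u_e(\lambda)}.$$
Since $s_e=\log R_e+(1+\kappa)\log(\lambda_e/c_e)$ and $1+\kappa=1/(1-\eta)$, every $\lambda$ satisfies
$$z_e=c_e\,e^{(1-\eta)s_e}R_e^\eta . \tag{4}$$
Thus (2) holds exactly when all residuals vanish.

**Proposition 5.** *Suppose $\eta L\leq1/9$, and write $\beta=5\sqrt{\eta L}$. If $0\leq s_e(\lambda)\leq\gamma$ for all $e$, then for all $e$,*
$$e^{-\gamma-\beta}\leq\frac{R_e(\lambda)^\eta}{\ell_e}\leq e^{\beta}\qquad\text{and}\qquad e^{-\gamma-\beta}\leq\frac{z_e(\lambda)}{x_e(c)}\leq e^{\gamma+\beta}.$$

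The proof deletes or contracts level sets of the ideal loads and then applies Proposition 4. These sets appear only in the analysis, and the algorithm never computes them.

## 4. Weight Adjustment Algorithm

By Proposition 5, it remains to make the residuals small. Iterating $\Psi_c$ would do so, but the contraction bound amplifies errors in the resistances by a factor $1/\eta$. We use a monotone iteration that tolerates much cruder estimates.

### 4.1 Algorithm Description

Rescale $c$ so that $\max_ec_e=1$, and set
$$\eta=\frac{\epsilon^2}{100L},\qquad J=\left\lceil\log_2\frac{4nmU}{\epsilon}\right\rceil,\qquad\sigma=\frac{\epsilon}{8J},\qquad\tau_j=2\sigma j .$$
In stage $j$, the algorithm lowers the weights of edges whose estimated residuals exceed $\tau_j$. It moves to the next stage once the total overload is small enough.

> **Algorithm 1.** Initialize $\lambda=m^{1/\kappa}c$ and $j=0$. While $j<J$, repeat the following round.
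>
> 1. Compute estimates $\widehat R_e$ with $|\log(\widehat R_e/R_e(\lambda))|\leq\sigma$ for all $e$.
> 2. With $u=u(\lambda)$, set
> $$\widehat s_e=\log\frac{\lambda_e\widehat R_e}{u_e}-\sigma,\qquad \widehat X=e^{2\sigma}\sum_eu_e\big(e^{\widehat s_e}-e^{\tau_j}\big)_+ .$$
> 3. If $\widehat X\leq n2^{-j-1}$, increase $j$ by one. Otherwise, update all weights by
> $$\lambda_e^{\rm new}=\lambda_ee^{-d_e},\qquad d_e=\tfrac12\min\{1,(\widehat s_e-\tau_j)_+\}.$$
>
> Output $\lambda$.

**Proposition 6.** *If the estimates in step 1 have the stated accuracy, Algorithm 1 stops within $31J/\eta$ rounds. Its output satisfies $0\leq s_e(\lambda)\leq\epsilon/2$ for all $e$.*

### 4.2 Summary of the Argument

Theorem 1 now follows by combining three facts.

1. By Proposition 6, the number of rounds is at most $31J/\eta=O(\epsilon^{-2}\log m\log(mU/\epsilon))$. We halt the algorithm after this many rounds in any case.
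2. By Appendix D, a round costs $\widetilde O(m\sigma^{-2})=\widetilde O(m\epsilon^{-2})$ operations in expectation, with failure probability at most $\delta\eta/(31J)$. Each round uses fresh randomness, so all rounds succeed with probability at least $1-\delta$.
3. Proposition 5 applies to the output with $\gamma=\beta=\epsilon/2$ and gives the bounds on the marginals. If the original target lies in $P(G)$, all the $\ell_e$ are equal. The ratio of any two resistances is then at most $\exp(3\epsilon/(2\eta))=(2m)^{150/\epsilon}$.

## 5. The Size of the Weights

For a half-integral target, (3) gives weights whose largest and smallest entries differ by a factor of at most $2(2m)^{50/\epsilon}$. The order of the exponent cannot be improved.

**Proposition 7.** *Let $0<\epsilon\leq1/100$. For infinitely many $m$, there are a simple series-parallel graph $G$ with $m$ edges and a point $x\in P(G)\cap\{1/2,1\}^E$ with the following property. Any $\lambda$ such that $e^{-\epsilon}x\leq z(\lambda)\leq e^\epsilon x$ satisfies*
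$$\frac{\max_e\lambda_e}{\min_e\lambda_e}\geq\frac13(\epsilon m)^{1/(50\epsilon)}.$$

The graph is built from nested triangles, each of which forces the resistance to drop by a constant factor. Along a chain of such triangles, the permitted errors add up to a constant after about $1/\epsilon$ steps. At that point the construction splits into two branches, and one of them inherits at most half of the error. This can be repeated about $\log(\epsilon m)$ times.

## Appendix A. Some Basics on Electrical Networks

We use the following standard facts for connected graphs; see Chapters 2 and 4 of Lyons and Peres (2016).

* **Kirchhoff's formula.** The effective resistance $R(v,w)$ is the total weight of the two-component spanning forests that separate $v$ from $w$, divided by the total weight of the spanning trees. Hence $z_e=\lambda_eR_e$.
* **Foster's identity.** The sum $\sum_e\lambda_eR_e$ is the number of vertices minus one. Loops have resistance zero.
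* **Rayleigh monotonicity.** Resistances do not decrease when conductances are lowered or edges are deleted. They do not increase when vertices are identified. Also, $R(t\lambda)=R(\lambda)/t$.
* **Metric property.** Effective resistance satisfies the triangle inequality.

Identifying all vertices other than one endpoint of $e$ shows that
$$R_e(\lambda)\geq 1\Big/\sum_{f}\lambda_f. \tag{5}$$

**Lemma 8.** *Let $x\in P(G)$ be positive and let $F$ be tight. The restriction of $x$ to any component of $(V,F)$ lies in the spanning tree polytope of that component. The contracted graph $G/F$, with edge set $E\setminus F$, is loopless, and the restriction of $x$ to it lies in $P(G/F)$.*

**Proof.** Each component satisfies its own rank inequality. These inequalities sum to the equality $x(F)=\operatorname{rk}(F)$, so each is an equality. For $A\subset E\setminus F$, we have
$$x(A)=x(A\cup F)-x(F)\leq\operatorname{rk}(A\cup F)-\operatorname{rk}(F).$$
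The right side is the rank of $A$ in $G/F$, and equality holds for $A=E\setminus F$. A loop $e$ of $G/F$ would have $x_e=0$. ∎

## Appendix B. Proofs of Propositions

**Proof of Proposition 2.** We follow Cohen and Peng (2015). By Rayleigh monotonicity, $\Psi_c$ preserves order and satisfies $\Psi_c(tr)=t^{1-\eta}\Psi_c(r)$. It is therefore a contraction with factor $1-\eta$ for the complete metric $\|\log r-\log r'\|_\infty$. So it has a unique fixed point $r^*$, and all its orbits converge to $r^*$. If $r\leq\Psi_c(r)$, the orbit of $r$ is nondecreasing, which gives $r\leq r^*$. The other case is symmetric. ∎

**Proof of Proposition 4.** Let $n$ be the number of vertices of the graph in question, so that $n-1\leq m$. Write $R=r^*$ and $\lambda=xR^{\eta-1}$. Then $R=R(\lambda)$ and $z=xR^\eta$. Define
$$M(a)=\frac1{n-1}\sum_ex_eR_e^a .$$
Both $x$ and $z$ sum to $n-1$, so $M(0)=M(\eta)=1$. For $0<a\leq1/2$, Lemma 3 gives
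$$M(a+\eta)\leq e^{3a}M(a),\qquad M(-a)\leq e^{3a}M(\eta-a). \tag{6}$$

Let $q=\sqrt{L/\eta}$ and $k=\lceil q\rceil$. Since $L>1$ and $\eta L\leq1/9$, we have $q\geq3L>3$ and $k\eta\leq\sqrt{\eta L}+\eta\leq1/2$. Applying (6) with $a=\eta,2\eta,\dots,k\eta$ yields
$$\max\{M((k+1)\eta),\,M(-k\eta)\}\leq\exp\big(3\eta k(k+1)/2\big).$$

Call an edge *large* if $z_e\geq1/(2m)$. Every edge satisfies
$$z_eR_e^{k\eta}\leq(n-1)M((k+1)\eta),\qquad z_eR_e^{-(k+1)\eta}\leq(n-1)M(-k\eta).$$
As $2m(n-1)\leq e^{2L}$, it follows for a large edge that
$$|\log R_e|\leq\frac{2L}{k\eta}+\frac{3(k+1)}2\leq2q+\frac32(q+2)\leq4.5q .$$

It remains to treat the other edges, whose marginals sum to less than $1/2$. Every cut has total marginal at least one, so the large edges form a connected spanning subgraph. The triangle inequality then gives $R_e\leq me^{4.5q}$ for all $e$. For $R_{\min}=\min_eR_e$, inequality (5) gives
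$$\frac1{R_{\min}}\leq\sum_e\frac{z_e}{R_e}\leq\frac1{2R_{\min}}+me^{4.5q},$$
and hence $1/R_{\min}\leq2me^{4.5q}$. Altogether, $|\log R_e|\leq4.5q+L\leq5q$ for all $e$. ∎

**Proof of Proposition 5.** Write $x=x(c)$, $r=R(\lambda)$ and $c'=c\,e^{(1-\eta)s}$. Then $c\leq c'\leq e^\gamma c$, and (4) says that $\lambda=c'r^{\eta-1}$. Fix an edge $e$ and let $b=\ell_e$.

For the upper bound, consider the set $\{f:\ell_f\leq b\}$, which is tight by (1). Let $H$ be its component containing $e$. By Lemma 8, the restriction of $x$ lies in $P(H)$. On $H$ we have $c'\geq x/b$. Deleting the edges outside $H$ and lowering the conductances on $H$, we obtain
$$r|_H\leq b\,\Psi_x^H(r|_H),$$
where the superscript indicates the graph in which resistances are computed. By homogeneity, $\widetilde r=b^{-1/\eta}r|_H$ satisfies $\widetilde r\leq\Psi^H_x(\widetilde r)$. Propositions 2 and 4 now give $r_e^\eta\leq be^\beta$.

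For the lower bound, let $K$ be obtained from $G$ by contracting $\{f:\ell_f<b\}$. This set is also tight by (1), so the restriction of $x$ lies in $P(K)$ by Lemma 8. On $K$ we have $c'\leq e^\gamma x/b$. Contracting edges and raising conductances can only lower resistances, so
$$r|_K\geq be^{-\gamma}\,\Psi_x^K(r|_K).$$
The same rescaling, with $be^{-\gamma}$ in place of $b$, gives $r_e^\eta\geq be^{-\gamma-\beta}$.

This proves the first assertion. The second follows from $z_e=c_e'r_e^\eta$ and $x_e=c_eb$. ∎

**Proof of Proposition 6.** Note that $\eta\leq\kappa\leq1$ and $\sigma\leq1/32$. In every round,
$$s_e-2\sigma\leq\widehat s_e\leq s_e. \tag{7}$$
Initially $u=c/m$, and $z_e=c_eR_e(c)\geq c_e/m$ by (5). Since also $z_e\leq 1$, the initial residuals lie in $[0,\log(mU)]$. The weights never increase, so $u_e\geq1/(mU)$ at all times.

*The effect of an update.* Consider an update in stage $j$, and write $\tau=\tau_j$. Since $e^{-1/2}\lambda\leq\lambda^{\rm new}\leq\lambda$, we have $R\leq R^{\rm new}\leq e^{1/2}R$. Therefore,
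$$s_e-(1+\kappa)d_e\leq s_e^{\rm new}\leq s_e-(1+\kappa)d_e+\tfrac12. \tag{8}$$
If $d_e=0$, then $u_e$ is unchanged and $z_e$ does not decrease. If $d_e>0$, then $(1+\kappa)d_e\leq2d_e\leq s_e-\tau$, so both $s_e$ and $s_e^{\rm new}$ are at least $\tau$. In particular, all residuals stay nonnegative.

Define the overload in stage $j$ by
$$X_j=\sum_e(z_e-e^{\tau_j}u_e)_+=n-1-\sum_e\min\{z_e,e^{\tau_j}u_e\}.$$
When $d_e=0$, the $e$th minimum does not decrease. When $d_e>0$, it changes from $e^\tau u_e$ to $e^\tau u_ee^{\kappa d_e}$. Hence
$$X_j^{\rm new}\leq X_j-\kappa e^{\tau}\sum_eu_ed_e. \tag{9}$$

*Correctness.* We have $X_0\leq n$, and (7) implies $X_{j+1}\leq\widehat X$ in every round of stage $j$. By (9) and the test in step 3, it follows that $X_j\leq n2^{-j}$ throughout stage $j$. At termination,
$$X_J\leq n2^{-J}\leq\frac{\epsilon}{4mU}\leq\frac\epsilon4u_e\qquad\text{for every }e.$$
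Since $\tau_J=\epsilon/4$, we conclude that $z_e\leq(e^{\epsilon/4}+\epsilon/4)u_e\leq e^{\epsilon/2}u_e$.

*The number of rounds.* Let $S=\max_e(s_e-\tau_j)$, where $j$ is the current stage. An edge with $s_e-\tau_j\geq3/2$ has $d_e=1/2$ by (7), and its residual drops by at least $\kappa/2$ by (8). Any other edge has $s_e^{\rm new}-\tau_j\leq2$. Thus an update gives
$$S^{\rm new}\leq\max\{2,S-\kappa/2\},$$
while a change of stage only lowers $S$. So at most $2\log(mU)/\kappa\leq2J/\kappa$ updates start with $S>2$.

Now consider an update that starts with $S\leq2$. For $0\leq t\leq2$, we have $e^t-1\leq6.4\min\{1,t\}$. Since the test in step 3 failed,
$$n2^{-j-1}<\widehat X\leq12.8\,e^{2\sigma}e^{\tau_j}\sum_eu_ed_e\leq14\,e^{\tau_j}\sum_eu_ed_e .$$
By (9), the update lowers $X_j$ by at least $\kappa n2^{-j}/28$. Each stage therefore contains at most $28/\kappa$ such updates. Adding the $J$ changes of stage, the number of rounds is at most $J+30J/\kappa\leq31J/\eta$. ∎

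**Proof of Proposition 7.** Let $k=\lfloor1/(50\epsilon)\rfloor$. Then
$$k\geq\frac1{100\epsilon},\qquad 2k+1\leq\frac1\epsilon,\qquad e^\epsilon-1\leq\frac1{40k}.$$

*The construction.* To *wrap* a network with terminals $v_0,v_1$, add a new vertex $v_2$ and the two edges $v_1v_2$ and $v_0v_2$, each with target $1/2$. The new terminals are $v_0,v_2$. Let $H_0$ be a single edge with target $1$. Obtain $H_i$ by joining two copies of $H_{i-1}$ in series and wrapping the result $k$ times.

Take $G=H_h$ with $h\geq1$. It has $m=(2k+1)2^h-2k$ edges. Choosing all edges with target $1$ and one edge from each wrapping always gives a spanning tree. Making the choices uniformly at random shows that the target $x$ lies in $P(G)$.

*Three networks in a cycle.* For a connected subnetwork $N$ that meets the rest of $G$ only in its two terminals, let $\Delta(N)=\operatorname{rk}(N)-z(N)$. Let $R(N)$ be the effective resistance in $G$ between these terminals.

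Suppose $G$ consists of three such networks $N_1,N_2,N_3$ joined in a cycle. Let $\rho_i$ be the resistance across $N_i$ in isolation, and let $\rho=\rho_1+\rho_2+\rho_3$. A spanning tree of $G$ restricts to a spanning tree in two of the networks, and to a two-component forest separating the terminals in the third. Kirchhoff's formula and the series and parallel laws give
$$\Delta(N_i)=\rho_i/\rho,\qquad R(N_i)=\rho\,\Delta(N_i)\big(1-\Delta(N_i)\big). \tag{10}$$

*A descending chain.* Start from $G$, where $\Delta(G)=0$, and undo the construction one step at a time. Undoing a wrapping changes $\Delta$ by $z_{v_1v_2}+z_{v_0v_2}-1\leq1/(40k)$. At a series junction $\Delta$ is additive, and we continue with the copy that has the smaller value. By induction, $\Delta\leq1/40$ on each copy of an $H_i$ that we visit, and $\Delta\leq1/20$ along the whole chain.

Suppose $N'$ is the wrapping of $N$ in this chain. Apply (10) to $N$, the edge $v_1v_2$, and the rest of $G$. The third network has the same terminals as $N'$. Its value of $\Delta$ is
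$$p=1-\Delta(N)-(1-z_{v_1v_2})=z_{v_1v_2}-\Delta(N)\in[0.44,0.51].$$
Consequently,
$$\frac{R(N)}{R(N')}=\frac{\Delta(N)(1-\Delta(N))}{p(1-p)}\leq\frac14 .$$

Suppose instead that $N$ is one of the two copies in a series junction $N'$. Apply (10) to the two copies and the rest of $G$, which is connected because $N'$ is wrapped. Since $\Delta(N)\leq\Delta(N')\leq1/2$, we get $R(N)\leq R(N')$.

The chain undoes $kh$ wrappings and ends at a single edge $f$. If $g$ is the edge joining the terminals of $G$, then $R_f\leq4^{-kh}R_g$. All marginals lie in $[1/3,1]$, so
$$\frac{\lambda_f}{\lambda_g}=\frac{z_fR_g}{z_gR_f}\geq\frac13(2^h)^{2k}\geq\frac13(2^h)^{1/(50\epsilon)}\geq\frac13(\epsilon m)^{1/(50\epsilon)}. \qquad ∎$$

## Appendix C. Proof of Lemma 3

Both inequalities are linear in $x$, so we may assume that $x$ is the indicator vector of a spanning tree $T$. We first show that for every $D>0$,
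$$\sum_{e\in T}\left(1-\frac{R_e}{D}\right)_+\leq\sum_{e\in E}z_e\min\left\{1,\frac{2D}{R_e}\right\}. \tag{11}$$

Root $T$ at any vertex. Let $h(v)$ be the sum of $R_e$ along the path in $T$ from the root to $v$, and let $\xi$ be uniform on $[0,D)$. Define $N$ to consist of the root and of every vertex $v$, with parent $w$, such that $(h(w),h(v)]$ meets $\xi+D\mathbb Z$. The latter event has probability $\min\{1,R_{vw}/D\}$. We can therefore fix $\xi$ so that
$$n-|N|\geq\sum_{e\in T}(1-R_e/D)_+ . \tag{12}$$

For a vertex $v$, let $v'$ be its nearest ancestor in $N$, possibly $v$ itself. The interval $(h(v'),h(v)]$ avoids $\xi+D\mathbb Z$. By the triangle inequality,
$$R(v,v')\leq h(v)-h(v')\leq D.$$

Now identify all vertices of $N$, and let $R'$ denote the resistances in the resulting graph. Rayleigh monotonicity gives $R_e'\leq R_e$. It also shows that every vertex is within resistance $D$ of the identified vertex, so that $R'_e\leq2D$. The new graph has $n-|N|+1$ vertices, and Foster's identity yields
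$$n-|N|=\sum_e\lambda_eR_e'\leq\sum_e\lambda_e\min\{R_e,2D\}.$$
Together with (12), this proves (11).

Subtracting both sides of (11) from $n-1=|T|=\sum_ez_e$ gives
$$\sum_{e\in E}z_e\left(1-\frac{2D}{R_e}\right)_+\leq\sum_{e\in T}\min\left\{1,\frac{R_e}{D}\right\}. \tag{13}$$
Integrating (13) against $aD^{a-1}\,dD$ over $(0,\infty)$, we obtain
$$\frac{2^{-a}}{1+a}\sum_{e\in E}z_eR_e^a\leq\frac1{1-a}\sum_{e\in T}R_e^a .$$
Integrating (11) against $aD^{-a-1}\,dD$, we obtain
$$\frac1{1+a}\sum_{e\in T}R_e^{-a}\leq\frac{2^a}{1-a}\sum_{e\in E}z_eR_e^{-a}.$$

Both inequalities of the lemma thus hold with the factor $2^a(1+a)/(1-a)$. The logarithm of this factor is convex on $[0,1/2]$, vanishes at $0$, and equals $\log(3\sqrt2)<3/2$ at $1/2$. Hence the factor is at most $e^{3a}$. ∎

## Appendix D. Some Implementation Details

Step 1 of Algorithm 1 uses the sketch of Spielman and Srivastava (2011). We include the argument to show that its operation count does not depend on the range of the weights.

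Let $B$ be the signed incidence matrix of $G$, with rows $b_e^T$, and let $Q=B^T\operatorname{diag}(\lambda)B$. Then $R_e=b_e^TQ^+b_e$. Fix a failure probability $\delta'$. The algorithm of Kyng and Sachdeva (2016) computes a sparse Cholesky factorization of a matrix $\widetilde Q$ such that
$$\tfrac12Q\preceq\widetilde Q\preceq\tfrac32Q$$
with probability at least $1-\delta'/2$. The expected cost of computing the factorization, and of applying $\widetilde Q^+$ to a vector, is $O(m\operatorname{polylog}(m/\delta'))$ operations for arbitrary positive weights.

Define the symmetric operator
$$Z=\frac12\sum_{i=0}^{t-1}\left(I-\frac12\widetilde Q^+Q\right)^i\widetilde Q^+ .$$
The nonzero eigenvalues of $Q^{1/2}ZQ^{1/2}$ lie in $[1-(2/3)^t,1]$. For a suitable $t=O(\log(1/\sigma))$, the quantity
$$\|\operatorname{diag}(\lambda)^{1/2}BZb_e\|^2=b_e^TZQZb_e$$
is therefore within a factor $e^{\pm\sigma/2}$ of $R_e$.

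By the Johnson–Lindenstrauss lemma, a normalized random sign matrix $\Pi$ with $O(\sigma^{-2}\log(m/\delta'))$ rows preserves these $m$ squared norms within $e^{\pm\sigma/2}$, with probability at least $1-\delta'/2$ (Achlioptas, 2003). Each row of $\Pi\operatorname{diag}(\lambda)^{1/2}BZ$ requires one application of $Z$. The estimate $\widehat R_e$ is the squared distance between the two columns of this matrix indexed by the endpoints of $e$. The total cost is $O(m\sigma^{-2}\operatorname{polylog}(m/(\sigma\delta')))$ operations. Steps 2 and 3 of Algorithm 1 take $O(m)$ operations.
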